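# t-structures and annihilators of local cohomology over arbitrary Noetherian rings and stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all t-structures on the bounded derived category of an arbitrary commutative Noetherian ring. More generally, we classify the tensor t-structures on $D^b_{\rm coh}$ of an arbitrary Noetherian algebraic stack, with arbitrary supports. No dualizing complex, excellence, finite dimension or compact generation is assumed. The answer involves an invariant $\delta$, a codimension corrected by the depth of formal fibres. The same invariant gives a form of Faltings' annihilator theorem valid over every Noetherian ring. In particular, the local-global principle for annihilators of local cohomology holds in all degrees over every Noetherian ring.

## 1. Introduction

All rings are commutative. We write a t-structure as $(\mathcal U,\mathcal V)=(D^{\le0},D^{\ge1})$, and put $\overline{\mathbb Z}=\mathbb Z\cup\{\pm\infty\}$. The notation $x\rightsquigarrow y$ means $y\in\overline{\{x\}}$.

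A Thomason filtration $\phi$ on a Noetherian space is the same as a $\overline{\mathbb Z}$-valued function $f$ that is nondecreasing under specialization, via $\phi(i)=\{f\ge i\}$. The *weak Cousin condition* says that $f(y)\le f(x)+1$ for every immediate specialization $x\rightsquigarrow y$.

A Noetherian scheme is *CM-excellent* [Č] if it is universally catenary, its formal fibres are Cohen–Macaulay, and each integral closed subscheme has a nonempty Cohen–Macaulay open subscheme.

### 1.1. Previous results

**t-structures.** Perverse coherent t-structures were constructed by Deligne, Bezrukavnikov, Gabber [G] and Kashiwara [Kas]. Arinkin and Bezrukavnikov [AB] constructed them on Noetherian stacks with affine diagonal and a dualizing complex.

Stanley [St] showed that every t-structure on $D^b(\operatorname{mod}R)$ comes from a weak Cousin function. Weak Cousin functions are known to classify the (tensor) t-structures in these cases:

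- rings with a dualizing complex (Alonso Tarrío, Jeremías López and Saorín [AJS]);
- CM-excellent rings of finite dimension (Takahashi [T]);
- CM-excellent schemes of finite dimension, with closed supports (Clark, Lank, Manali Rahul and Parker [CLMP]);
- algebraic spaces with a dualizing complex, without supports (Lank [La]).

Hrbek and Martini [HM] showed that CM-excellence cannot be dropped. A general classification therefore needs a different condition.

**Annihilators.** For ideals $\mathfrak a,\mathfrak b$ and a finitely generated module $M$, let $f^{\mathfrak b}_{\mathfrak a}(M)$ be the infimum of the $i$ such that no power of $\mathfrak b$ kills $H^i_{\mathfrak a}(M)$. Faltings' annihilator theorem [F1] computes this number over quotients of regular rings. Kawasaki [Kaw] extended it to CM-excellent rings, and Takahashi [T] to complexes over such rings.

The *local-global principle* asks whether
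$$f^{\mathfrak b}_{\mathfrak a}(M)=\inf_{\mathfrak q}f^{\mathfrak bR_{\mathfrak q}}_{\mathfrak aR_{\mathfrak q}}(M_{\mathfrak q})$$
over every Noetherian ring; see [Ra], [BRS] and the introduction of [DZ]. It was known:

- for $\mathfrak a=\mathfrak b$ (Faltings [F2]);
- in degrees $\le1$ (Raghavan [Ra]);
- in degrees $\le2$, and for rings of dimension $\le4$ (Brodmann, Rotthaus and Sharp [BRS]);
- for CM-excellent rings, by Kawasaki's theorem.

To my knowledge, the general case was open.

### 1.2. New results

For primes $\mathfrak p\subseteq\mathfrak q$ of a Noetherian ring $R$, put $B=\widehat{R_{\mathfrak q}}$ and
$$\delta(\mathfrak p,\mathfrak q)=\min\{\operatorname{depth}(B_P/\mathfrak pB_P)+\dim B/P\ :\ P\in\operatorname{Spec}B\text{ lies over }\mathfrak p\}.$$
Equivalently, $\delta(\mathfrak p,\mathfrak q)$ is the least $i$ for which $H^i_{\mathfrak q}(R_{\mathfrak q}/\mathfrak pR_{\mathfrak q})$ is a faithful $R/\mathfrak p$-module (Lemma 2.5). For CM-excellent rings it equals $\operatorname{ht}(\mathfrak q/\mathfrak p)$.

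**Theorem A.** *Let $R$ be any Noetherian ring. The t-structures on $D^b(\operatorname{mod}R)$ are in bijection with the functions $f\colon\operatorname{Spec}R\to\overline{\mathbb Z}$ such that:*

1. *$f(\mathfrak p)\le f(\mathfrak q)\le f(\mathfrak p)+\delta(\mathfrak p,\mathfrak q)$ whenever $\mathfrak p\subseteq\mathfrak q$;*
2. *for each $\mathfrak p$, we have $f(\mathfrak q)\le f(\mathfrak p)+\operatorname{depth}(R_{\mathfrak q}/\mathfrak pR_{\mathfrak q})$ for all $\mathfrak q$ in some nonempty open subset of $V(\mathfrak p)$.*

*The aisle attached to $f$ consists of the $M$ with $H^i(M)_{\mathfrak p}=0$ whenever $i>f(\mathfrak p)$. If $R$ is semilocal, then (1) implies (2).*

Now let $X$ be a Noetherian algebraic stack, meaning locally Noetherian, quasi-compact and quasi-separated. Let $W\subseteq|X|$ be closed under specialization. Write $D_W\subseteq D^b_{\rm coh}(X)$ for the complexes supported in $W$.

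A t-structure on $D_W$ is *tensor* if $R\mathcal Hom(L,N)\in D^{\ge1}(X)$ for all $L\in\mathcal U$ and $N\in\mathcal V$. On algebraic spaces this is the notion used in [CLMP] and [La], and on affine schemes it is automatic (Lemma 3.1).

Let $Z_x$ be the reduced closed substack on $\overline{\{x\}}$, and put $\sup_xM=\sup\{i:x\in\operatorname{Supp}\mathcal H^iM\}$. Section 2 defines $\operatorname{depth}_xM$ and $\delta(x,y)$ on stacks. Call $f\colon W\to\overline{\mathbb Z}$ *admissible* if:

- **(A1)** $f(x)\le f(y)\le f(x)+\delta(x,y)$ for all $x\rightsquigarrow y$ in $W$;
- **(A2)** for each $x\in W$, we have $f(y)\le f(x)+\operatorname{depth}_y\mathcal O_{Z_x}$ for all $y$ in some nonempty open subset of $Z_x$.

Put
$$\mathcal U_f=\{M\in D_W:\ \sup\nolimits_xM\le f(x)\text{ for all }x\in W\},$$
$$\mathcal V_f=\{M\in D_W:\ \operatorname{depth}_xM>f(x)\text{ for all }x\in\operatorname{Supp}M\}.$$

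**Theorem B.** *For every Noetherian algebraic stack $X$ and every specialization-closed $W\subseteq|X|$, the map $f\mapsto(\mathcal U_f,\mathcal V_f)$ is a bijection from admissible functions to tensor t-structures on $D_W$.*

This contains the four classifications listed above. It also settles the case with supports left open in [La, Remark 1.6], and gives a global version of the Hrbek–Martini converse, as asked for in [CLMP]. See Section 4.

**Theorem C.** *Let $R$ be any Noetherian ring, let $\mathfrak a,\mathfrak b$ be ideals, and let $M\in D^b(\operatorname{mod}R)$. Then*
$$f^{\mathfrak b}_{\mathfrak a}(M)=\inf\{\operatorname{depth}M_{\mathfrak p}+\delta(\mathfrak p,\mathfrak q):\mathfrak p\not\supseteq\mathfrak b,\ \mathfrak q\supseteq\mathfrak a+\mathfrak p\}=\inf_{\mathfrak q}f^{\mathfrak bR_{\mathfrak q}}_{\mathfrak aR_{\mathfrak q}}(M_{\mathfrak q}).$$

The main input for Theorem C is a generic freeness theorem.

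**Theorem D.** *Let $R$ be any Noetherian ring, $\mathfrak p$ a prime, and $M\in D^b(\operatorname{mod}R)$. There is $t\in R\setminus\mathfrak p$ such that each $H^i_{\mathfrak p}(M)_t$ is the union of a chain of $R_t$-submodules $0=N_0\subseteq N_1\subseteq\cdots$ whose successive quotients are finitely generated projective $(R/\mathfrak p)_t$-modules. In particular, $H^i_{\mathfrak p}(M)_t\to H^i_{\mathfrak p}(M_{\mathfrak p})$ is injective.*

Results of this type were proved by Hochster and Roberts [HR] in the graded case, by Smith [Sm] for algebras over a base domain, and by Hochster and Yao [HY] under hypotheses that provide a generic local duality.

### 1.3. Method

We use duality only over complete local rings and their localizations, where it is always available. The local computation is the one behind Grothendieck's finiteness theorem. Applying that theorem to perverse truncations is Deligne's idea (see [AB]), and the use of Koszul complexes in a Noetherian induction appears in [T].

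To pass from a point to an open subset of its closure, we use two generic statements that need no hypotheses on the ring: Lemma 2.2 and Theorem D. Truncations are constructed inside $D^b_{\rm coh}$, so we need no classification of t-structures on $D_{\rm qc}$.

## 2. Local invariants

### 2.1. Local algebra

Let $(B,\mathfrak m,k)$ be a Noetherian local ring and $N$ a bounded below complex with finitely generated cohomology. Its depth is
$$\operatorname{depth}N=\inf\{i:\operatorname{Ext}^i_B(k,N)\ne0\}=\inf\{i:H^i_{\mathfrak m}(N)\ne0\}.$$
It is finite if $N\neq0$ [FI]. It is at least the degree of the lowest cohomology module of $N$, with equality if that module has finite length.

Suppose that $N$ is bounded and that $B$ has a normalized dualizing complex $\omega$, as it does when it is complete. Put $K^i(N)=\operatorname{Ext}_B^{-i}(N,\omega)$. These modules are finitely generated and almost all zero. By local duality [Ha, V.6], $H^i_{\mathfrak m}(N)$ is the Matlis dual of $K^i(N)$, so the two have the same annihilator.

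If $P$ is a prime with $\dim B/P=c$, then $\omega_P[-c]$ is a normalized dualizing complex of $B_P$. Hence
$$K^{j+c}(N)_P\cong K^j(N_P),\tag{1}$$
and therefore
$$\inf\{i:K^i(N)_P\ne0\}=\operatorname{depth}N_P+\dim B/P.\tag{2}$$

### 2.2. Points of a stack

We use the following standard facts [LMB, Ol]. The space $|X|$ is Noetherian and sober. For $L,N\in D^b_{\rm coh}(X)$, the complex $R\mathcal Hom(L,N)$ lies in $D^+_{\rm coh}(X)$ and commutes with flat pullback.

Let $I_x$ be the ideal of $Z_x$. A *chart* is a smooth morphism $u\colon U\to X$ with $U$ an affine scheme.

The scheme $u^{-1}(Z_x)$ is reduced, and each of its generic points $v$ maps to $x$. Indeed, an irreducible open neighbourhood of $v$ in $u^{-1}(Z_x)$ has open image in $Z_x$. This image contains $x$, so $u(v)\rightsquigarrow x$, and thus $u(v)=x$.

If $w\in U$ and $w'\in U'$ are points of two charts with the same image in $|X|$, then a third pointed chart $(U'',w'')$ maps smoothly to both. One takes $U''$ étale over $U\times_XU'$.

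A *complete local ring at $y\in|X|$* is a ring $B=\widehat{\mathcal O}_{U,v}$, where $u\colon U\to X$ is a chart and $v$ is a generic point of $u^{-1}(Z_y)$. For a scheme one can take $B=\widehat{\mathcal O}_{X,y}$. The preceding remarks give three properties.

- The map $\operatorname{Spec}B\to X$ is flat and $I_yB=\mathfrak m$. Every prime other than $\mathfrak m$ lies over a proper generization of $y$.
- If $x\rightsquigarrow y$, then $I_xB$ is a proper ideal. Its minimal primes lie over $x$, by going down.
- Any two complete local rings at $y$ map to a third by flat local maps $B\to B''$ over $X$ with $\mathfrak mB''=\mathfrak m''$. To see this, replace $w''$ above by a generic point of the preimage of $Z_y$ that specializes to it.

Write $M_B$ for the pullback of $M$ to $B$. Define
$$\operatorname{depth}_yM=\operatorname{depth}M_B,\qquad \delta(x,y)=\min_{P\text{ over }x}\{\operatorname{depth}(B_P/I_xB_P)+\dim B/P\}.$$
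By flat base change, $\operatorname{depth}_yM$ is independent of $B$. Proposition 2.3 shows the same for $\delta$.

**Lemma 2.1.** *For $L,N\in D^b_{\rm coh}(X)$, we have $R\mathcal Hom(L,N)\in D^{\ge1}$ if and only if $\operatorname{depth}_yN>\sup_yL$ for all $y\in|X|$.*

*Proof.* Put $E=R\mathcal Hom(L,N)$. Over a complete local ring at $y$,
$$R\operatorname{Hom}_B(k,E_B)\cong R\operatorname{Hom}_k\big(k\otimes^{\mathbf L}_BL_B,\ R\operatorname{Hom}_B(k,N_B)\big).$$
With Nakayama's lemma this gives Foxby's formula $\operatorname{depth}_yE=\operatorname{depth}_yN-\sup_yL$.

If $E\in D^{\ge1}$, all these depths are at least $1$. Otherwise the lowest cohomology sheaf of $E$ lies in a degree $j\le0$. At a generic point $y$ of its support we then have $\operatorname{depth}_yE=j$. ∎

**Lemma 2.2 (generic depth formula).** *Let $M\in D^b_{\rm coh}(X)$ and $x\in|X|$. There is an open subset $G\subseteq Z_x$ containing $x$ with the following property. For every point $w$ of a chart $U$ lying over $G$, and every flat local map $\mathcal O_{U,w}\to C$ of Noetherian local rings,*
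$$\operatorname{depth}M_C=\operatorname{depth}_xM+\operatorname{depth}C/I_xC.$$
*In particular, $\operatorname{depth}_yM=\operatorname{depth}_xM+\operatorname{depth}_y\mathcal O_{Z_x}$ for $y\in G$.*

*Proof.* If $x\notin\operatorname{Supp}M$, take $G=Z_x\setminus\operatorname{Supp}M$. Otherwise put $e=\operatorname{depth}_xM\in\mathbb Z$.

For $w\in u^{-1}(Z_x)$, choose generators $a=(a_1,\dots,a_r)$ of $I_x\mathcal O_{U,w}$. Let $\operatorname{Kos}(a;M_w)$ be the tensor product of $M_w$ with the Koszul complex placed in degrees $0,\dots,r$. Its cohomology modules are finitely generated over $\mathcal O_{U,w}/I_x$, and almost all are zero. Call $w$ *good* if they are all free over this ring and the lowest nonzero one is in degree $e$.

Adding a redundant generator replaces $\operatorname{Kos}$ by $\operatorname{Kos}\oplus\operatorname{Kos}[-1]$. So goodness does not depend on $a$. It is an open condition on $u^{-1}(Z_x)$. It ascends and descends along flat local maps, so it depends only on the image of $w$ in $|X|$. The good points thus form the preimage of an open subset $G\subseteq Z_x$.

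Let $\mathcal O_{U,w}\to C$ be flat and local, and let $k$ be the residue field of $C$. The $a_i$ vanish in $k$, so
$$R\operatorname{Hom}_C(k,\operatorname{Kos}(a;M_C))\cong\bigoplus_{i=0}^rR\operatorname{Hom}_C(k,M_C)[-i]^{\oplus\binom ri}.$$
Hence $\operatorname{Kos}(a;M_C)$ and $M_C$ have the same depth.

If $w$ is a generic point of $u^{-1}(Z_x)$, then $\mathcal O_{U,w}/I_x$ is a field. The Koszul cohomology is then free and of finite length, and by the equality of depths it begins in degree $e$. So $x\in G$.

Finally, let $w$ be good. The cohomology modules of $\operatorname{Kos}(a;M_C)$ are free over $C/I_xC$ and begin in degree $e$. Put $d=\operatorname{depth}C/I_xC$. Then $\tau^{\le e}\operatorname{Kos}$ has depth $e+d$, and $\tau^{>e}\operatorname{Kos}$ has larger depth. So $\operatorname{depth}M_C=e+d$. ∎

**Proposition 2.3.** *Let $x\rightsquigarrow y$, let $B$ be a complete local ring at $y$, and let $M\in D^b_{\rm coh}(X)$. Then*
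$$\inf\{i:\operatorname{Supp}K^i(M_B)\text{ contains a prime over }x\}=\operatorname{depth}_xM+\delta(x,y).\tag{3}$$
*Moreover, $\delta(x,y)$ is independent of $B$.*

*Proof.* Let $P$ lie over $x$. By (2) and Lemma 2.2 with $C=B_P$,
$$\inf\{i:K^i(M_B)_P\ne0\}=\operatorname{depth}_xM+\operatorname{depth}(B_P/I_xB_P)+\dim B/P.$$
Minimizing over $P$ gives (3).

Let $B\to B''$ be flat and local with $\mathfrak mB''=\mathfrak m''$. Then $\omega\otimes_BB''$ is a normalized dualizing complex of $B''$, so $K^i(M_{B''})=K^i(M_B)\otimes_BB''$. The map $\operatorname{Spec}B''\to\operatorname{Spec}B$ is surjective, so the left side of (3) is the same for $B$ and $B''$. Now take $M=\mathcal O_{Z_x}$, which has depth $0$ at $x$. ∎

**Corollary 2.4.** *In the same notation:*

*(a) $\operatorname{depth}_yM\le\operatorname{depth}_xM+\delta(x,y)$.*

*(b) If $i<\operatorname{depth}_xM+\delta(x,y)$ for every proper generization $x$ of $y$, then $H^i_{\mathfrak m}(M_B)$ has finite length.*

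*Proof.* Part (a) follows from (3), since $K^i(M_B)=0$ for $i<\operatorname{depth}_yM$. In (b), formula (3) shows that $K^i(M_B)$ is supported at $\mathfrak m$. ∎

For a Noetherian $R$-algebra $B$ and a finitely generated $B$-module $K$, we have
$$\sqrt{\operatorname{Ann}_RK}=\bigcap_{P}(P\cap R),\tag{4}$$
where $P$ runs over the finitely many minimal primes of $\operatorname{Supp}_BK$, and $P\cap R$ denotes the contraction.

**Lemma 2.5.** *Let $\mathfrak p\subseteq\mathfrak q$ be primes of a Noetherian ring $R$, and put $B=\widehat{R_{\mathfrak q}}$.*

*(a) $\delta(\mathfrak p,\mathfrak q)$ is the least $i$ with $\operatorname{Ann}_RH^i_{\mathfrak q}(R_{\mathfrak q}/\mathfrak pR_{\mathfrak q})=\mathfrak p$.*

*(b) Let $P$ be a minimal prime of $\mathfrak pB$, and put $c=\dim B/P$. For $M\in D^b(\operatorname{mod}R)$,*
$$\operatorname{Ann}_RH^j_{\mathfrak p}(M_{\mathfrak p})=\operatorname{Ann}_R\big(K^{j+c}(M_B)_P\big).$$

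*Proof.* Part (a) follows from (3) and (4) with $M=R/\mathfrak p$.

For (b), the map $R_{\mathfrak p}\to B_P$ is faithfully flat and $\mathfrak pB_P$ is $PB_P$-primary. So $H^j_{\mathfrak p}(M_{\mathfrak p})$ has the same annihilator in $R$ as $H^j_{\mathfrak p}(M_{\mathfrak p})\otimes B_P=H^j_{P}(M_{B_P})$. Now use local duality over $B_P$ and (1). ∎

## 3. The classification

**Lemma 3.1.** *If $X$ is an algebraic space, a t-structure on $D_W$ is tensor if and only if $\mathcal U$ is stable under tensoring with perfect complexes in $D^{\le0}(X)$. If $X$ is an affine scheme, every t-structure on $D_W$ is tensor.*

*Proof.* Let $L\in\mathcal U$, $N\in\mathcal V$ and $E=R\mathcal Hom(L,N)$. For perfect $Q$ we have $\operatorname{Hom}(Q\otimes^{\mathbf L}L,N)=\operatorname{Hom}(Q,E)$. Since $\mathcal U={}^\perp\mathcal V$, a tensor t-structure has the stated stability.

Conversely, suppose the lowest nonzero cohomology sheaf $H$ of $E$ lies in degree $j\le0$. Approximation by perfect complexes [SP, Tag 08HH] gives a perfect $Q\in D^{\le0}$ with a nonzero map to $H$. Then
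$$\operatorname{Hom}(Q[-j]\otimes^{\mathbf L}L,N)=\operatorname{Hom}(Q,H)\ne0,$$
so $Q[-j]\otimes^{\mathbf L}L\notin\mathcal U$, and stability fails.

If $X$ is affine we may take $Q=\mathcal O_X$. This contradicts $\mathcal U[1]\subseteq\mathcal U$. ∎

For any function $f\colon W\to\overline{\mathbb Z}$ and $M\in D_W$, put
$$S(M)=\{y\in\operatorname{Supp}M:\operatorname{depth}_yM\le f(y)\}.$$
Thus $M\in\mathcal V_f$ if and only if $S(M)=\emptyset$. We have $S(M[-1])\subseteq S(M)$, and $S(M_2)\subseteq S(M_1)\cup S(M_3)$ for a triangle $M_1\to M_2\to M_3$.

The category $\mathcal U_f$ is closed under $[1]$ and extensions, and $\mathcal V_f$ is closed under $[-1]$. Lemma 2.1 gives
$$R\mathcal Hom(\mathcal U_f,\mathcal V_f)\subseteq D^{\ge1},\qquad\text{hence}\qquad\operatorname{Hom}(\mathcal U_f,\mathcal V_f)=0.\tag{5}$$

**Proposition 3.2.** *Every tensor t-structure on $D_W$ equals $(\mathcal U_f,\mathcal V_f)$ for a unique function $f$ that is nondecreasing under specialization.*

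*Proof.* Put $f(x)=\sup\{\sup_xL:L\in\mathcal U\}$. This is nondecreasing because supports of coherent sheaves are closed. By definition $\mathcal U\subseteq\mathcal U_f$, and Lemma 2.1 gives $\mathcal V\subseteq\mathcal V_f$. By (5),
$$\mathcal U_f\subseteq{}^\perp\mathcal V=\mathcal U,\qquad\mathcal V_f\subseteq\mathcal U^\perp=\mathcal V.$$
For uniqueness, note that when $f$ is nondecreasing, $\mathcal O_{Z_x}[-n]\in\mathcal U_f$ exactly when $n\le f(x)$. ∎

**Proposition 3.3.** *If $f$ is nondecreasing and $(\mathcal U_f,\mathcal V_f)$ is a t-structure, then $f$ is admissible.*

*Proof.* Fix $x\in W$. If $f(x)=+\infty$, the conditions at $x$ hold trivially. Otherwise let $n>f(x)$ be an integer, put $M=\mathcal O_{Z_x}[-n]$, and take the truncation triangle $L\to M\to N$.

Since $\operatorname{depth}_xM=n$, we have $S(M)\subseteq Z_x\setminus\{x\}$. The triangle $N[-1]\to L\to M$ gives $S(L)\subseteq S(M)$.

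At a generic point $z$ of $\operatorname{Supp}L$, the cohomology of $L$ has finite length. So $\operatorname{depth}_zL\le\sup_zL\le f(z)$, that is, $z\in S(L)$. All generic points of $\operatorname{Supp}L$ therefore lie in $Z_x\setminus\{x\}$, and $x\notin\operatorname{Supp}L$.

Thus $M\to N$ is an isomorphism near $x$. In particular $\operatorname{depth}_xN=n$ and $Z_x\subseteq\operatorname{Supp}N$. For $y\in Z_x$, Corollary 2.4(a) gives
$$f(y)<\operatorname{depth}_yN\le n+\delta(x,y).$$
For $y$ in the nonempty open set $Z_x\setminus\operatorname{Supp}L$ we also have
$$f(y)<\operatorname{depth}_yN=n+\operatorname{depth}_y\mathcal O_{Z_x}.$$

If $f(x)$ is finite, take $n=f(x)+1$ to get (A1) and (A2). If $f(x)=-\infty$, let $n\to-\infty$ in the first inequality. This gives $f=-\infty$ on $Z_x$, so both conditions again hold. ∎

It remains to construct truncation triangles. Condition (A2) enters through the next lemma.

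**Lemma 3.4.** *If $f$ satisfies (A2) and $M\in D_W$, then $S(M)$ contains the generic points of its closure.*

*Proof.* Let $x$ be a generic point of $\overline{S(M)}$. Then $x\in\operatorname{Supp}M$, and $S(M)\cap Z_x$ is dense in $Z_x$. Suppose $x\notin S(M)$, so that $\operatorname{depth}_xM>f(x)$. By Lemma 2.2 and (A2), all $y$ in some nonempty open subset of $Z_x$ satisfy
$$\operatorname{depth}_yM=\operatorname{depth}_xM+\operatorname{depth}_y\mathcal O_{Z_x}>f(x)+\operatorname{depth}_y\mathcal O_{Z_x}\ge f(y).$$
This contradicts density. ∎

**Lemma 3.5.** *Let $M\in D^b_{\rm coh}(X)$ and $y\in\operatorname{Supp}M$. Let $B$ be a complete local ring at $y$, and put $e=\operatorname{depth}_yM$. Suppose that $H=H^e_{\mathfrak m}(M_B)$ has finite length. Then there is a triangle $L\to M\to M'$ in $D^b_{\rm coh}(X)$ such that:*

- *$L\in D^{\le e}$ and $\operatorname{Supp}L\subseteq Z_y$;*
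- *$H^i_{\mathfrak m}(M'_B)=0$ for $i\le e$, and $H^i_{\mathfrak m}(M'_B)\cong H^i_{\mathfrak m}(M_B)$ for $i>e$.*

*Proof.* Choose $s\geq1$ with $\mathfrak m^sH=0$. Put
$$L=\tau^{\le e}R\mathcal Hom(\mathcal O_X/I_y^s,M),$$
with the map to $M$ induced by $\mathcal O_X\to\mathcal O_X/I_y^s$. This is a bounded coherent complex supported on $Z_y$.

We have $I_yB=\mathfrak m$, and $R\Gamma_{\mathfrak m}M_B$ begins in degree $e$. Therefore
$$L_B=\tau^{\le e}R\operatorname{Hom}_B(B/\mathfrak m^s,R\Gamma_{\mathfrak m}M_B)=\operatorname{Hom}_B(B/\mathfrak m^s,H)[-e]=H[-e],$$
and $L_B\to M_B$ induces an isomorphism on $H^e_{\mathfrak m}$. Let $M'$ be the cone, and use the long exact sequence. ∎

**Proposition 3.6.** *If $f$ is admissible, then $(\mathcal U_f,\mathcal V_f)$ is a tensor t-structure.*

*Proof.* Call $M\in D_W$ *truncatable* if there is a triangle $L\to M\to N$ with $L\in\mathcal U_f$ and $N\in\mathcal V_f$. By (5), it suffices to show that every $M$ is truncatable. By the octahedral axiom, if $L\to M\to M'$ is a triangle with $L\in\mathcal U_f$ and $M'$ truncatable, then $M$ is truncatable.

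We use Noetherian induction on the closed set $T=\overline{S(M)}$. If $T=\emptyset$, then $M\in\mathcal V_f$. Otherwise let $y$ be a generic point of $T$, and let $B$ be a complete local ring at $y$.

A proper generization $x$ of $y$ is not in $S(M)$. So either $\operatorname{depth}_xM=\infty$, or $x\in W$ and, by (A1),
$$\operatorname{depth}_xM+\delta(x,y)>f(x)+\delta(x,y)\ge f(y).$$
By Corollary 2.4(b), $H^i_{\mathfrak m}(M_B)$ has finite length for every integer $i\le f(y)$. Only finitely many of these modules are nonzero.

Apply Lemma 3.5 repeatedly to remove them, beginning with the lowest. Each complex $L$ that occurs is supported on $Z_y$ and lies in $D^{\le e}$ for some $e\le f(y)$. It belongs to $\mathcal U_f$ because $f$ is nondecreasing.

We obtain $M'\in D_W$ such that $y\notin S(M')$, the complex $M'$ agrees with $M$ outside $Z_y$, and $M$ is truncatable if $M'$ is. In particular $S(M')\subseteq S(M)\cup Z_y\subseteq T$.

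If $\overline{S(M')}$ were equal to $T$, Lemma 3.4 would give $y\in S(M')$. So $\overline{S(M')}\subsetneq T$, and $M'$ is truncatable by induction. ∎

Propositions 3.2, 3.3 and 3.6 prove **Theorem B**.

**Proof of Theorem A.** The bijection follows from Theorem B and Lemma 3.1. Suppose now that $R$ is semilocal, and fix $\mathfrak p$. It suffices to find $t\notin\mathfrak p$ such that
$$\delta(\mathfrak p,\mathfrak q)\le\operatorname{depth}R_{\mathfrak q}/\mathfrak pR_{\mathfrak q}\qquad\text{for all }\mathfrak q\in V(\mathfrak p)\setminus V(t).$$

Let $B$ run over the completions of $R$ at maximal ideals containing $\mathfrak p$. Consider the finitely many minimal primes $P$ of the supports of the modules $K^i(B/\mathfrak pB)$. Choose $t\notin\mathfrak p$ lying in every contraction $P\cap R$ that strictly contains $\mathfrak p$.

Let $\mathfrak q\in V(\mathfrak p)\setminus V(t)$ and $j=\operatorname{depth}R_{\mathfrak q}/\mathfrak pR_{\mathfrak q}$. Let $B$ be the completion at a maximal ideal containing $\mathfrak q$. Choose a minimal prime $Q$ of $\mathfrak qB$, and put $c=\dim B/Q$. By Lemma 2.5(b), the nonzero module $H^j_{\mathfrak q}(R_{\mathfrak q}/\mathfrak pR_{\mathfrak q})$ has the same annihilator in $R$ as $K^{j+c}(B/\mathfrak pB)_Q$.

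Hence $Q$ contains a minimal prime $P$ of $\operatorname{Supp}K^{j+c}(B/\mathfrak pB)$, and this annihilator lies in $P\cap R$. Since $t\notin P$, we have $P\cap R=\mathfrak p$. Lemma 2.5(a) gives $\delta(\mathfrak p,\mathfrak q)\le j$. ∎

## 4. Consequences and examples

**Corollary 4.1.** *Suppose $X$ has a surjective chart $u\colon U\to X$ with $U$ CM-excellent. Then (A1) implies (A2). Moreover, $\delta(x,y)$ is the least dimension of an irreducible component of $\operatorname{Spec}(\mathcal O_{U,v}/I_x)$, for any generic point $v$ of $u^{-1}(Z_y)$.*

*Proof.* The reduced scheme $u^{-1}(Z_x)$ has a dense Cohen–Macaulay open subscheme. Let $G\subseteq Z_x$ be its image, an open set containing $x$. The Cohen–Macaulay property ascends and descends along smooth maps, so $u^{-1}(Z_x)$ is Cohen–Macaulay at every point over $G$.

Put $B=\widehat{\mathcal O}_{U,v}$. Since the formal fibres are Cohen–Macaulay, $B_P/I_xB_P$ is Cohen–Macaulay for every $P$ over $x$. Since $B$ is catenary, the number $\operatorname{depth}(B_P/I_xB_P)+\dim B/P$ is then the largest dimension of a component of $\operatorname{Spec}B/I_xB$ through $P$.

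All minimal primes of $I_xB$ lie over $x$. So $\delta(x,y)$ is the least dimension of a component of $\operatorname{Spec}B/I_xB$. By Ratliff's theorem [Ma, §31], a universally catenary local domain has equidimensional completion. This gives the stated value.

For $y\in G$ we have $\operatorname{depth}_y\mathcal O_{Z_x}=\dim B/I_xB\ge\delta(x,y)$. So (A1) implies (A2). ∎

For a Noetherian CM-excellent scheme, of any dimension, this gives $\delta(x,y)=\dim\mathcal O_{Z_x,y}$. Admissibility is then the weak Cousin condition.

For a Noetherian stack of finite type over a field, it gives $\delta(x,y)=\dim Z_x-\dim Z_y$. Thus, on a connected such stack, the nontrivial tensor t-structures on $D^b_{\rm coh}(X)$ correspond exactly to the monotone and comonotone perversities of [AB].

The next result addresses the guiding question of [La], on how tensor t-structures behave in the étale topology, for all Noetherian algebraic spaces.

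**Corollary 4.2.** *Let $X$ be any Noetherian algebraic space and $u\colon U\to X$ a surjective étale chart. Then $f\colon W\to\overline{\mathbb Z}$ is admissible if and only if $f\circ u$ is admissible on $u^{-1}(W)$.*

*Proof.* There are no nontrivial specializations within a fibre of $u$ [SP, Tag 03IM]. So the points $w$ over $x$ are exactly the generic points of $u^{-1}(Z_x)$, and $u^{-1}(Z_x)$ coincides with $Z_w$ near $w$.

For any $v$ over $y$, the ring $\widehat{\mathcal O}_{U,v}$ is a complete local ring both at $v$ and at $y$. Hence
$$\delta_X(x,y)=\min\{\delta_U(w,v):u(w)=x,\ w\rightsquigarrow v\}.$$
This proves the equivalence for (A1). The equivalence for (A2) follows from the agreement of $u^{-1}(Z_x)$ and $Z_w$ near $w$, together with the openness of $u$. ∎

If $X$ has a dualizing complex, then $U$ is CM-excellent, and immediate specializations lift and descend along $u$ [La, Lemma 4.1]. So the tensor t-structures on $D_W$ correspond to the weak Cousin functions on $W$. This is the main theorem of [La], now with arbitrary supports.

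**Corollary 4.3.** *Let $X$ be a Noetherian scheme with a function $d\colon|X|\to\mathbb Z$ such that $d(y)=d(x)+1$ for all immediate specializations $x\rightsquigarrow y$. Then $(\mathcal U_d,\mathcal V_d)$ is a t-structure on $D^b_{\rm coh}(X)$ if and only if $X$ is CM-excellent.*

*Proof.* For $x\rightsquigarrow y$, put $C=\widehat{\mathcal O}_{Z_x,y}$, so that $d(y)-d(x)=\dim C$. Condition (A2) says that each $Z_x$ has a nonempty Cohen–Macaulay open subscheme.

For a prime $P$ of $C$ over $x$,
$$\operatorname{depth}C_P+\dim C/P\le\dim C_P+\dim C/P\le\dim C.$$
Condition (A1) says that equality always holds throughout. All minimal primes of $C$ lie over $x$, and $C$ is catenary. So (A1) says that the formal fibres are Cohen–Macaulay and every such $C$ is equidimensional. By Ratliff's theorem, the latter is equivalent to $X$ being universally catenary. ∎

**Example 4.4 (weak Cousin is not necessary on stacks).** Over a field, the stack $[\mathbb A^n/\mathrm{GL}_n]$ with $n\ge1$ has two points $\eta\rightsquigarrow0$, and $\delta(\eta,0)=n$. Up to shift it has exactly $n+1$ nontrivial tensor t-structures, given by $0\le f(0)-f(\eta)\le n$. Only two satisfy the weak Cousin condition.

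**Example 4.5 (weak Cousin is not sufficient on rings).** By Lech's theorem [Le], a complete local ring of positive depth containing a field is the completion of a Noetherian local domain. Let $(R,\mathfrak m)$ be such a domain with completion $\mathbb C[[x,y,z]]/(z^2,yz)$.

The embedded prime $(y,z)$ lies over $0$. So $\delta(0,\mathfrak m)=1$, although $\dim R=2$. The nontrivial t-structures on $D^b(\operatorname{mod}R)$ correspond exactly to the nondecreasing integer-valued functions with $f(\mathfrak m)\le f(0)+1$. The height function is weak Cousin but is excluded.

**Example 4.6 ((A2) is needed).** Hochster's construction [Ho] gives a two-dimensional Noetherian domain with infinitely many maximal ideals and two further properties. Each nonzero element lies in only finitely many maximal ideals. The local ring at each maximal ideal is essentially of finite type over a field and is not Cohen–Macaulay.

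The height function satisfies (A1), but fails (A2) at the zero ideal. It defines a t-structure over every local ring of this domain, but not over the domain itself.

## 5. Proof of Theorem D

Write $\mathfrak p=(a_1,\dots,a_r)$ with $r\ge1$. Put $A=R/\mathfrak p$, let $\kappa$ be its fraction field, and let $S=A[X_1,\dots,X_r]$ with the standard grading. To *shrink* means to invert an element of $R\setminus\mathfrak p$. All constructions below commute with shrinking.

Call a graded $S$-module $N$ *tame* if each $N_n$ is a finitely generated projective $A$-module and the graded dual
$$N^*=\bigoplus_n\operatorname{Hom}_A(N_{-n},A)$$
is a finitely generated $S$-module. Shrinking preserves tameness.

We construct a spectral sequence converging to $H^*_{\mathfrak p}(M)$ and show that each page is tame after shrinking. We then show that only finitely many pages matter.

**Step 1.** *If $N'\to N\to N''$ is a complex of tame modules with homogeneous maps, its homology is tame after shrinking.*

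The dual complex consists of finitely generated graded $S$-modules. By Grothendieck's generic freeness [Ma, Theorem 24.1], we may shrink so that its homology and the cokernels of its two maps are free over $A$. Their graded pieces are then projective.

So in each degree the dual complex is a split complex of finitely generated projective $A$-modules. Taking homology therefore commutes with $(-)^*$, which proves the claim.

**Step 2.** *The spectral sequence.*

Represent $M$ by a bounded complex of finitely generated modules. Let $C=\check C(a_1,\dots,a_r;M)$ be the extended Čech complex. It is bounded and computes $H^*_{\mathfrak p}(M)$. Consider the extended Rees complex
$$\mathcal M=\bigoplus_{n\in\mathbb Z}\mathfrak p^nM\,T^n\subseteq M[T^{\pm1}]$$
over $R[\mathfrak pT,T^{-1}]$, where $\mathfrak p^n=R$ for $n\le0$.

Localization is exact, so $\check C(a_1T,\dots,a_rT;\mathcal M)$ is a graded subcomplex of $C[T^{\pm1}]$. Write its degree $n$ part as $(F^nC)T^n$. Then
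$$F^{n+1}C\subseteq F^nC,\qquad\bigcup_nF^nC=C,\qquad\mathfrak pF^nC\subseteq F^{n+1}C.$$
Since $\mathcal M/T^{-1}\mathcal M=\operatorname{gr}_{\mathfrak p}M$, we also have
$$\operatorname{gr}_FC=\check C(X_1,\dots,X_r;\operatorname{gr}_{\mathfrak p}M),$$
where $X_i$ acts as $a_iT$.

We claim that $F^nC$ is acyclic for $n\gg0$. The terms of $\mathcal M_{\ge0}$ are finitely generated graded $R[X_1,\dots,X_r]$-modules. By Serre's theorem, their local cohomology with respect to $(X)$ vanishes in large degrees. The quotient $\mathcal M/\mathcal M_{\ge0}$ is $(X)$-power torsion and lives in negative degrees, so its Čech complex also lives in negative degrees. The claim follows.

Choose $n_0$ such that $F^nC$ is acyclic for $n\ge n_0$. Replacing $C$ by $C/F^{n_0}C$ changes neither its cohomology nor the $E_1$-page of its spectral sequence. The filtration is now exhaustive with $F^{n_0}=0$, so the spectral sequence converges [W, Theorem 5.5.1].

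Write $E^i_k=\bigoplus_nE_k^{n,i-n}$. Multiplication by $a_j$ is a chain map raising the filtration by one. Hence each $E_k^i$ is a graded $S$-module, and $d_k\colon E^i_k\to E^{i+1}_k$ is $S$-linear and homogeneous. Only finitely many $i$ occur. We have
$$E^i_1=H^i_{(X)}(\operatorname{gr}_{\mathfrak p}M),\qquad E^i_\infty=\operatorname{gr}_FH^i_{\mathfrak p}(M).$$

**Step 3.** *For each fixed $k\ge1$, all $E_k^i$ are tame after shrinking.*

Resolve $\operatorname{gr}_{\mathfrak p}M$ by a bounded above complex $L$ of finitely generated graded free $S$-modules. The complex $\check C(X;S)$ is a bounded complex of flat modules, quasi-isomorphic to $H^r_{(X)}(S)[-r]$. Therefore
$$E^i_1=H^{i-r}\big(H^r_{(X)}(S)\otimes_SL\big).$$
The module $H^r_{(X)}(S)$ of inverse polynomials is tame, with dual $S(-r)$. Step 1, applied for finitely many $i$, proves the claim for $k=1$. Applying Step 1 to $(E_k,d_k)$ gives the inductive step.

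**Step 4.** *Degeneration.*

By Step 3, $E^i_1\otimes_A\kappa$ is the graded dual of a finitely generated graded $\kappa[X_1,\dots,X_r]$-module. It therefore satisfies the descending chain condition on graded submodules.

Let $Z^i_k\subseteq E^i_1$ be the submodule of elements on which $d_1,\dots,d_{k-1}$ vanish. These form a descending chain, with $Z^i_k/Z^i_{k+1}\cong d_k(E^i_k)$. So there is $k_0$ such that $d_k\otimes\kappa=0$ for all $k\ge k_0$. Shrinking does not affect this property.

Shrink so that all $E^i_{k_0}$ are tame. They are then torsion-free over $A$, so $d_{k_0}\otimes\kappa=0$ forces $d_{k_0}=0$. Thus $E_{k_0+1}=E_{k_0}$ is again torsion-free. By induction, and with no further shrinking, all later differentials vanish.

So $E_\infty=E_{k_0}$ is tame, and $N_j=F^{n_0-j}H^i_{\mathfrak p}(M)$ is the required chain. Elements of $R\setminus\mathfrak p$ act injectively on its successive quotients, and hence on its union. This gives the last assertion of Theorem D. ∎

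## 6. The annihilator theorem

Let $R$ be a Noetherian ring and let $Y\subseteq\operatorname{Spec}R$ be specialization-closed. Call an $R$-module $N$ *$Y$-small* if $V(\operatorname{Ann}_RN)\subseteq Y$. This property passes to subquotients and extensions, and is preserved by $R$-linear functors. For $Y=V(\mathfrak b)$, it says that a power of $\mathfrak b$ kills $N$.

**Theorem 6.1.** *Let $M\in D^b(\operatorname{mod}R)$ and $n\in\mathbb Z$, and let $Y,Z\subseteq\operatorname{Spec}R$ be specialization-closed. Assume one of the following:*

*(i) $Z$ is closed;*

*(ii) every $\operatorname{Spec}R/\mathfrak p$ has a nonempty Cohen–Macaulay open subscheme.*

*Then the following are equivalent:*

*(a) $H^i_Z(M)$ is $Y$-small for all $i<n$;*

*(b) $H^i_Z(M)_{\mathfrak q}$ is $Y$-small for all $i<n$ and all primes $\mathfrak q$;*

*(c) $\operatorname{depth}M_{\mathfrak p}+\delta(\mathfrak p,\mathfrak q)\ge n$ whenever $\mathfrak p\subseteq\mathfrak q$, $\mathfrak p\notin Y$ and $\mathfrak q\in Z$.*

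Case (i), with $Y=V(\mathfrak b)$ and $Z=V(\mathfrak a)$, is **Theorem C**. Case (ii) and Corollary 4.1 recover the annihilator theorems of Kawasaki and Takahashi, which the proof does not use.

*Proof.* Put
$$e(\mathfrak q)=\inf\{i:H^i_{\mathfrak q}(M_{\mathfrak q})\text{ is not }Y\text{-small}\}.$$
Let $B=\widehat{R_{\mathfrak q}}$. By local duality and (4), $H^i_{\mathfrak q}(M_{\mathfrak q})$ is $Y$-small if and only if every prime in $\operatorname{Supp}K^i(M_B)$ lies over a point of $Y$. So Proposition 2.3 gives
$$e(\mathfrak q)=\inf\{\operatorname{depth}M_{\mathfrak p}+\delta(\mathfrak p,\mathfrak q):\mathfrak p\subseteq\mathfrak q,\ \mathfrak p\notin Y\}.$$
Thus (c) says that $e(\mathfrak q)\ge n$ for all $\mathfrak q\in Z$.

For $\mathfrak p\subseteq\mathfrak q$, Lemma 2.5(b) gives an integer $c\le\operatorname{ht}(\mathfrak q/\mathfrak p)$ such that, for every $j$, the annihilator of $H^{j+c}_{\mathfrak q}(M_{\mathfrak q})$ kills $H^j_{\mathfrak p}(M_{\mathfrak p})$. Hence
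$$e(\mathfrak q)\le e(\mathfrak p)+\operatorname{ht}(\mathfrak q/\mathfrak p).\tag{6}$$

**(a) ⇒ (b).** Localization preserves $Y$-smallness.

**(b) ⇒ (c).** For $\mathfrak q\in Z$ there is a spectral sequence
$$H^s_{\mathfrak q}\big(H^j_Z(M)_{\mathfrak q}\big)\Rightarrow H^{s+j}_{\mathfrak q}(M_{\mathfrak q}),$$
with $s\ge0$ and $j$ bounded below. The terms with $s+j<n$ are $Y$-small. So $e(\mathfrak q)\ge n$.

**(c) ⇒ (a).** We show, by Noetherian induction on the closed set $T$, that $H^i_{Z\cap T}(M)$ is $Y$-small for $i<n$. In case (i) we consider only closed sets $T\subseteq Z$. The case $T=\emptyset$ is trivial.

Let $\mathfrak p$ be a generic point of $T$. Choose $t\notin\mathfrak p$ as in Theorem D, and such that $T\setminus V(t)=V(\mathfrak p)\setminus V(t)$. Put $A=(R/\mathfrak p)_t$. In case (ii), arrange also that $A$ is Cohen–Macaulay. There is a triangle
$$R\Gamma_{Z\cap T\cap V(t)}M\to R\Gamma_{Z\cap T}M\to R\Gamma_Z\big((R\Gamma_{\mathfrak p}M)_t\big).$$
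The induction hypothesis applies to the first term. Put $N^j=H^j_{\mathfrak p}(M)_t$. By the hypercohomology spectral sequence of the third term, it suffices to show that $H^s_Z(N^j)$ is $Y$-small whenever $s\ge0$ and $s+j<n$.

Suppose first that $j<e(\mathfrak p)$. By Theorem D, $N^j$ embeds in the $Y$-small module $H^j_{\mathfrak p}(M_{\mathfrak p})$. So $N^j$ and $H^s_Z(N^j)$ are $Y$-small. If $\mathfrak p\in Z$, then $e(\mathfrak p)\ge n$, and this covers every relevant $j$. Case (i) is therefore complete.

In case (ii) it remains to treat $j\ge e(\mathfrak p)$, so that $s<n-e(\mathfrak p)$. By (6), every $\mathfrak q\in Z\cap V(\mathfrak p)$ satisfies $\operatorname{ht}(\mathfrak q/\mathfrak p)\ge n-e(\mathfrak p)>s$.

Since $A$ is Cohen–Macaulay, $H^s_{\mathfrak c}(A)=0$ for every ideal $\mathfrak c$ with $V(\mathfrak c)\subseteq Z$. Taking the colimit over $\mathfrak c$ gives $H^s_Z(A)=0$.

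By Theorem D, $N^j$ is an increasing union of iterated extensions of projective $A$-modules. Local cohomology commutes with filtered colimits, so $H^s_Z(N^j)=0$. This completes the induction. ∎
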